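\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\mm}{\mathbf m}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title{Simultaneous resolution of Zariski equisingular hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $V$ be a germ of reduced hypersurface in $\CC^l\times\CC^n$, regarded as a family of hypersurfaces $V_t\subset\CC^n$. Project it along a coordinate direction, take the discriminant, project again, and continue in this way, always keeping the parameters $t$. The family is {\em Zariski equisingular} if the process ends with an empty discriminant. (Section \ref{zef} has the precise definition.) For $n=2$ Zariski \cite{Z1} showed that this is the condition for the curves $V_t$ to be resolved all at once. That principle is at work in the calculation of vertical monodromy by Kennedy and McEwan \cite{KM}, who apply one toric transformation to all the transverse slices of a quasi-ordinary surface and then proceed recursively with a ``derived surface.''

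We prove that simultaneous resolution exists in every dimension. {\em Every Zariski equisingular family has an embedded resolution which is an isomorphism off the singular locus of $V$, and whose total transform has normal crossings relative to the parameters} (Theorem \ref{main}). There is no restriction on the singular locus, the number of parameters, or the projections. If the projections are transverse, we obtain a strong simultaneous resolution in the sense of Teissier \cite{Te}.

Zariski's theory \cite{Z2,Z3} has long been known to give topological triviality \cite{Va}. Whether it gives simultaneous resolution is the question of Lipman's article \cite{Li}, which proposed to reduce it, by Jung's method, to a problem about quasi-ordinary singularities. That problem was treated for surfaces by Ban and McEwan \cite{BM}, and in general by Villamayor \cite{Vi} and Gonz\'alez P\'erez \cite{GP}. Villamayor thereby obtained a weak form of simultaneous resolution, which is the closest result to ours. As usual with Jung's method, his construction modifies everything lying over the singularities of the discriminant, and it need not be an isomorphism off the singular locus of $V$. The stronger question is discussed as an open one in Parusi\'nski's survey \cite{Pa}. For isolated surface singularities, a non-embedded answer is given by Laufer's theorem \cite{La}.

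One might hope to resolve such a family as Hironaka would, by blowing up smooth centers in the singular loci of its strict transforms. Luengo \cite{Lu} found that equisingularity can be lost after one such blowup. We show that the hope itself is false: there is a family of surfaces, equisingular for general projections, which no sequence of this kind resolves simultaneously (Theorem \ref{counter}).

Our construction is recursive, in the manner of \cite{KM}, but it treats all the successive discriminants at once and uses weighted blowups. Centers combining coordinates with fractional monomials come from Abramovich, Temkin, and W{\l}odarczyk \cite{ATW} and Quek \cite{Q}; compare also \cite{ABTW}. Testing equisingularity on families of arcs is an idea used by Parusi\'nski and P\u{a}unescu \cite{PP}. The new points are a choice of weights which keeps the whole system of discriminants intact, and a way of stopping before any smooth point of $V$ is touched.

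Section \ref{lem} contains two general lemmas, and section \ref{zef} reviews Zariski equisingularity. The recursive step is carried out in section \ref{mod}, and the main theorem is stated and proved in section \ref{sim}. The last section presents the counterexample.

\section{Approximation and triviality lemmas}\label{lem}

The first lemma lets us change an equation without changing its hypersurface, up to isomorphism. It is a case of Tougeron's implicit function theorem \cite{To}. We write $\partial_i$ for $\partial/\partial x_i$, and $\mathfrak m$ for the maximal ideal of $\CC\{t,x\}$.

\begin{lemma}\label{approx}
Suppose that $f$ and the ideal $\mathfrak j=(\partial_1f,\dots,\partial_nf)$ vanish at the origin, and that $\beta\in\mathfrak m\cdot((f)+\mathfrak j^2)$. Then there is an automorphism $\Phi(t,x)=(t,x+\psi)$, with all $\psi_i\in\mathfrak m\mathfrak j$, for which $f\circ\Phi$ is a unit times $f+\beta$.
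\end{lemma}

\begin{proof}
Write $f+\beta=(1+\alpha)(f+\sum\beta_{ik}\,\partial_if\,\partial_kf)$ with $\alpha,\beta_{ik}\in\mathfrak m$. We look for $\psi_i=\sum_k\psi_{ik}\partial_kf$. By Taylor's formula,
$$
f(t,x+\psi)-f(t,x)=\sum(\psi_{ik}+Q_{ik})\,\partial_if\,\partial_kf,
$$
where each $Q_{ik}$ is holomorphic in $t$, $x$, and the unknowns, and vanishes to second order in the unknowns. The equations $\psi_{ik}+Q_{ik}=\beta_{ik}$ have a solution in $\mathfrak m$ by the ordinary implicit function theorem. Since $\psi_i\in\mathfrak m^2$, the map $\Phi$ is an automorphism.
\end{proof}

The second lemma says that a product structure descends along a finite map.

\begin{lemma}\label{trivial}
Let $X$ be a normal germ with a hypersurface $E$ and a map $t:X\to(\CC^l,0)$. Suppose there is a finite surjective map of normal germs $\rho:U_0\times\CC^l\to X$ such that $t\circ\rho$ is the projection and $\rho^{-1}E$ has the form $E_0\times\CC^l$. Let $I$ be an ideal generated by functions which vanish only on $E$. Then there is an isomorphism $X\cong X_0\times\CC^l$ over $\CC^l$ under which $I$ is pulled back from $X_0$.
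\end{lemma}

\begin{proof}
Since $X$ is normal, the trace of a holomorphic function is holomorphic. Thus
$$
\delta_i(h)=\frac{1}{\deg\rho}\Tr\left(\frac{\partial(h\circ\rho)}{\partial t_i}\right)
$$
is a vector field on $X$ lifting $\partial/\partial t_i$. If $h$ vanishes on $E$ then so does $\delta_i(h)$; hence $\delta_i$ is tangent to $E$. If $h$ vanishes only on $E$, it follows that $\delta_i(h)/h$ has no poles in codimension one, and is therefore holomorphic. So $\delta_i$ preserves $I$. Composing the flows of $\delta_1,\dots,\delta_l$ gives the isomorphism.
\end{proof}

\section{Zariski equisingular families}\label{zef}

Let $W$ be a neighborhood of the origin in $\CC^l\times\CC^n$, with coordinates $(t,x)$. We shrink it whenever convenient. A {\em Zariski system} is a sequence $f_0=1,f_1,\dots,f_n$ in which
$$
f_j\in\CC\{t,x_1,\dots,x_{j-1}\}[x_j]
$$
is a reduced Weierstrass polynomial, of degree $d_j\geq0$, whose discriminant vanishes only where $f_{j-1}$ does. The family $V=\{f=0\}$ is {\em Zariski equisingular} if, for some choice of the coordinates $x$, there is such a system with $f=f_n$. The system is {\em transverse} if $f_j\in(x_1,\dots,x_j)^{d_j}$ for every $j$. When $V$ has constant dimensionality type along a smooth subvariety, which is the hypothesis in Lipman's question, general polynomial projections provide a transverse system for which that subvariety is $\{x=0\}$. For all of this see \cite{Z3,Pa}.

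For $p\in W$, let $m_j(p)$ be the order of vanishing of $f_j$ at $p$ in the $x_j$-direction. For $S\subset\{1,\dots,n\}$, let $W_S$ be the set on which $f_j$ vanishes exactly when $j\in S$. The next lemma goes back to Varchenko \cite{Va}; we include a short proof.

\begin{lemma}\label{strata}
Locally $W_S$ is the graph of a holomorphic map of the variables $t$ and $x_j$ $(j\notin S)$, and each $m_j$ is locally constant on it.
\end{lemma}

\begin{proof}
Work at a point $p\in W_S$. Call these variables $y$ and treat them as parameters. Replace each $f_j$ with $j\in S$ by its Weierstrass polynomial at $p$. This reduces us to the case in which $p=0$ and $S=\{1,\dots,n\}$. It suffices to show that $f_1=\dots=f_n=0$ has just one solution over each $y$, since its coordinates are then successive means of roots. By induction we may assume that $x_1=\dots=x_{n-1}=0$ is the only solution of the first $n-1$ equations.

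Choose a polydisk $P$ in the variables $(y,x_1,\dots,x_{n-1})$ whose $x_i$-disk contains all the roots of $f_i$, for each $i<n$. Let $P^*$ be the complement of $f_1\cdots f_{n-1}=0$. It is an iterated fiber bundle over the $y$-polydisk, with punctured disks as fibers. Any point $(y_0,0)$ is the center of arbitrarily small polydisks $P_0$ with the same property, and a comparison of fibers shows that $P_0\cap P^*\to P^*$ is a homotopy equivalence.

Suppose that $f_n$ has two distinct roots over $(y_0,0)$. Then over a small $P_0$ we have $f_n=gh$, with $g$ and $h$ monic of positive degree and with nowhere vanishing resultant. Since $f_n$ is unramified over $P^*$, the factors continue to $P^*$, and then to $P$ by boundedness. Their resultant has no zeros on $P^*$. It has a logarithm on $P_0\cap P^*$, hence on $P^*$, and so it has no zeros on $P$. This is absurd, since $g$ and $h$ have a common root at the origin.
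\end{proof}

Let $Z$ denote the singular locus of $V$.

\begin{lemma}\label{sing}
The set $Z$ is defined by $f=\partial_1f=\dots=\partial_nf=0$. The codimension in $W$ of any irreducible component of $Z$ equals the number of $f_j$ vanishing identically on it.
\end{lemma}

\begin{proof}
Let $p\in V\cap W_S$, and let $k\geq0$ be the largest index with $f_k(p)\neq0$. The Weierstrass polynomials of $f_{k+1},\dots,f_n$ at $p$ form a Zariski system with parameters $(t,x_1,\dots,x_k)$. By Lemma \ref{strata} their common zero set is a section $P$ over the parameter space, and it contains $W_S$ near $p$. Since $P\subset V$, the differential of $f$ vanishes at a point of $P$ exactly when $\partial_{k+1}f,\dots,\partial_nf$ do. This proves the first assertion.

It also shows that $V$ is singular at a point of $P$ exactly when the slice obtained by fixing the parameters is singular there. These slices are reduced. By Varchenko's theorem \cite{Va}, their embedded topological type is constant along $P$. By the theorems of A'Campo \cite{AC} and L\^e \cite{Le}, a reduced hypersurface germ with the embedded topological type of a smooth one is smooth. So if $p\in Z$, then $Z$ contains $W_S$ near $p$. Taking $p$ to be a general point of a component gives the second assertion.
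\end{proof}

In particular the singular locus of $V_t$ is the fiber of $Z$ over $t$.

\section{Models and derived models}\label{mod}

We will blow up {\em weighted ideals} $J=(h_1^{1/w_1},\dots,h_p^{1/w_p})$ on normal spaces. The order of $J$ along an arc is $\min(\ord h_i)/w_i$. By the blowup of $J$ we mean the normalized blowup of the ordinary ideal generated by the $h_i^{L/w_i}$, for sufficiently divisible $L$. On it, $J$ defines an effective $\QQ$-Cartier divisor. We write $J\sim J'$ if two weighted ideals at a point have the same order along all arcs through that point which are not contained in some fixed nowhere dense analytic set. By the valuative criterion for integral dependence \cite{LT}, they then have the same blowup and define the same divisor on it.

A {\em toric germ} $\Sigma$ is the germ of $\Spec\CC[K\cap M]\times\CC^r$ at the product of the fixed point and the origin. Here $M$ is a lattice, possibly zero, and $K$ is a strictly convex rational cone of full dimension. We write $\chi^\mu$ for the monomials, allowing fractional exponents, and $y$ for the coordinates on $\CC^r$. The boundary $\partial\Sigma$ is the complement of the product of the torus with $\CC^r$. Any normal toric variety has this form near each of its points.

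Fix a Zariski system. Let $\pi:X\to W$ be a composition of blowups of weighted ideals whose zero sets lie over $Z$. Let $E\subset X$ be the union of the inverse images of these zero sets, and let $A_j$ and $B_j$ $(1\leq j\leq n)$ be effective $\QQ$-Cartier divisors supported on $E$. We call these data a {\em model} if at each $q\in X$ there is a {\em chart}, by which we mean a finite surjective map of germs
$$
\rho:(U,o)=(\Sigma\times\CC^S,o)\to(X,q),\qquad S\subset\{1,\dots,n\},
$$
with the three properties below. We write $\xi_j$ $(j\in S)$ for the coordinates on $\CC^S$, and $\OO_j$ for the ring of germs on $U$ independent of the $\xi_i$ with $i>j$.
\begin{enumerate}
\item
The inverse image of $E$ is $\partial\Sigma\times\CC^S$. Up to translation, the parameters $t$ are among the coordinates $y$. The divisors $A_j$ and $B_j$ are defined by holomorphic functions $a_j$ and $b_j$ on $\Sigma$.
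\item
Each $x_j$ belongs to $\OO_j$. For $j\in S$ we have $x_j=\tau_j+a_j\xi_j$ with $\tau_j\in\OO_{j-1}$.
\item
Each $g_j=f_j/b_j$ is holomorphic. It is a unit if $j\notin S$. If $j\in S$, it vanishes at $o$ to finite positive order along the $\xi_j$-axis.
\end{enumerate}
For example $X=W$ is a model, with all the divisors zero.

On a model, put
$$
g_{jk}=\frac{a_j^k}{b_j}\,\partial_j^kf_j .
$$
Up to units and the extraction of roots, these functions are defined on $X$ without reference to a chart. For $j\in S$, property (2) shows that $g_{jk}=\partial^kg_j/\partial\xi_j^k$. Let $m_j(q)$ be the least $k$ for which $g_{jk}(q)\neq0$. This is an upper semicontinuous function on $X$, bounded by $d_j$, and off $E$ it agrees with the function of section \ref{zef}. Write $\mm(q)=(m_1(q),\dots,m_n(q))$ and $|\mm|=\sum m_j$.

Define weights by $c_n=1$ and $c_{j-1}=(d_j+1)c_j$. What matters is that
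\begin{equation}\label{slow}
c_i>kc_j\qquad\text{whenever $i<j$ and $1\leq k\leq d_j$.}
\end{equation}
Fix a nonzero vector $\mm=(m_1,\dots,m_n)$. Let $e$ be a local equation of an effective $\QQ$-Cartier divisor $R$ supported on $E$; we also allow $e=0$, in which case $R$ is to be ignored. Near any point of the set
$$
\Lambda=\{q\in X:\ \mm(q)=\mm,\ e(q)=0\},
$$
the weighted ideal
\begin{equation}\label{center}
J=\left(e,\ g_{jk}^{1/(c_j(m_j-k))}\ :\ 1\leq j\leq n,\ 0\leq k<m_j\right)
\end{equation}
has $\Lambda$ as its zero set. Suppose that $\Gamma\subset\Lambda$ is open in $\Lambda$, closed in $X$, and lies over $Z$. Then there is a weighted ideal on $X$ equal to $J$ near $\Gamma$ and trivial elsewhere. Let $X'$ be its blowup and $\Theta$ the resulting divisor. Omitting pullbacks from the notation, put
$$
A_j'=A_j+c_j\Theta,\qquad B_j'=B_j+c_jm_j\Theta,\qquad R'=R-\Theta.
$$
Since $e$ is one of the generators of $J$, the divisor $R'$ is effective. We call $X'$ the {\em derived model} along $\Gamma$.

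\begin{theorem}\label{recursion}
The derived model is a model. At each point $q'$ lying over $\Gamma$ we have $m_j(q')\leq m_j$ for all $j$. Either one of these inequalities is strict, or else $e\neq0$ and $q'$ is not in the support of $R'$.
\end{theorem}

The idea is that $J$, although given by a global formula, is toric in a suitable chart. This is the place where equisingularity is used. Take a chart at $q\in\Gamma$. For each $j\in S$, the preparation theorem makes $g_j$ a unit of $\OO_j$ times a Weierstrass polynomial in $\xi_j$. For $j$ in increasing order, subtract from $\xi_j$ the mean of the roots, absorbing the change into $\tau_j$. The polynomials become
$$
F_j=\xi_j^{m_j}+\sum_{k=2}^{m_j}\alpha_{jk}\,\xi_j^{m_j-k},\qquad\alpha_{jk}\in\OO_{j-1}.
$$
Let $\bar\alpha_{jk}$ be the function on $\Sigma$ obtained by setting all $\xi_i=0$ in $\alpha_{jk}$.

\begin{lemma}\label{monomial}
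There is a weighted ideal $\mathfrak n$ on $\Sigma$, either zero or generated by finitely many fractional monomials, for which
$$
\mathfrak n\sim\bigl(e,\ \bar\alpha_{jk}^{1/(kc_j)}\bigr)\qquad\text{and}\qquad J\sim\bigl(\mathfrak n,\ \xi_j^{1/c_j}:j\in S\bigr).
$$
\end{lemma}

\begin{proof}
Along an arc in $U$ through $o$, let $r_j=\min_k(\ord\alpha_{jk})/k$. This is the least order of a root of $F_j$. Since the roots sum to zero, it is also the least order of a difference of two roots. (If $m_j=1$ it is infinite.) By the Leibniz rule we may replace $g_j$ by $F_j$ in (\ref{center}). The least value of $(\ord\partial^kF_j/\partial\xi_j^k)/(m_j-k)$ is the least order of a difference between $\xi_j$ and a root, namely $\min(\ord\xi_j,r_j)$. Therefore
$$
J\sim\bigl(e,\ \alpha_{jk}^{1/(kc_j)},\ \xi_j^{1/c_j}\bigr).
$$
The difference $\alpha_{jk}-\bar\alpha_{jk}$ lies in the ideal of the $\xi_i$ with $i<j$. By (\ref{slow}) we may thus replace $\alpha_{jk}$ by $\bar\alpha_{jk}$. It remains to show that $\mathfrak n_0=(e,\bar\alpha_{jk}^{1/(kc_j)})$ is equivalent to a monomial ideal.

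An arc $\sigma$ through the base point of $\Sigma$, not contained in the boundary, has the form
$$
\chi^\mu=s^{\langle v,\mu\rangle}\exp\langle h(s),\mu\rangle,\qquad y=y(s).
$$
Here $v$ is an integral vector positive on $K\setminus\{0\}$, while $h$ and $y$ are holomorphic and $y(0)=0$. We claim that the order of $\mathfrak n_0$ along $\sigma$ depends only on $v$.

After a substitution $s\mapsto s^N$, lift $\sigma$ to an arc in $U$ by taking each $\xi_j$ in turn to be a root of $F_j$. Along the lifted arc put
$$
\omega=\min\bigl(\ord e,\ r_j/c_j:j\in S\bigr)>0.
$$
Then $\ord\xi_i\geq r_i\geq c_i\omega$. If $\omega$ is finite, (\ref{slow}) shows that $\alpha_{jk}-\bar\alpha_{jk}$ has order strictly greater than $kc_j\omega$. If $\omega$ is infinite, this difference vanishes along the arc. In both cases $\omega$ is the order of $\mathfrak n_0$ along $\sigma$.

Two arcs with the same $v$ belong to a family $\sigma_\eta$, with $\eta$ in a disk, obtained by linear interpolation of $h$ and $y$. The order of $e$ is constant in this family, since $e$ is zero or a unit times a fractional monomial. We lift the whole family, one coordinate at a time. Suppose that the roots $\xi_i$ with $i<j$ have been chosen holomorphically in $(s,\eta)$. They determine $t,x_1,\dots,x_{j-1}$. For $s\neq0$ we are off the boundary, so that, among the $f_i$ with $i<j$, exactly those with $i\in S$ vanish. There the roots of $F_j$ correspond, by $x_j=\tau_j+a_j\xi_j$, to roots of $f_j$ with the same multiplicities. By Lemma \ref{strata}, applied to the system $f_1,\dots,f_j$, a multiple root cannot split as $(s,\eta)$ varies.

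The distinct roots of $F_j$ thus form an unramified covering of the region $s\neq0$. After a substitution $s\mapsto s^N$ they become holomorphic, and they extend across $s=0$ by boundedness. The difference of two distinct roots has no zeros for $s\neq0$, so it is a power of $s$ times a unit. Hence $r_j$ is independent of $\eta$. We choose one root as $\xi_j$ and continue. This proves the claim.

Write $\varphi(v)$ for the order of $\mathfrak n_0$. Reparametrizing an arc shows that $\varphi(Nv)=N\varphi(v)$. If $\mathfrak n_0$ is not zero, write it as $(h_1,\dots,h_p)^{1/L}$ and expand $h_i=\sum h_{i\mu}(y)\chi^\mu$. Let $\nu(v)$ be the least value of $\langle v,\mu\rangle$ among the exponents which occur. Clearly $L\varphi(v)\geq\nu(v)$. Choose $i$ for which this least value is attained. For a general point $\gamma$ of the torus and a general $y_0$, the finite sum
$$
\sum_{\langle v,\mu\rangle=\nu(v)}h_{i\mu}(sy_0)\chi^\mu(\gamma)
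$$
has finite order $\kappa$ in $s$. For $N>\kappa$, the arc $\chi^\mu=s^{N\langle v,\mu\rangle}\chi^\mu(\gamma)$, $y=sy_0$ gives $NL\varphi(v)\leq N\nu(v)+\kappa$. Letting $N$ grow, we find that $L\varphi=\nu$. So we may take $\mathfrak n$ to be the $L$th root of the ideal generated by the monomials which occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recursion}]
Away from $\Gamma$ nothing has changed, so let $q'$ lie over $q\in\Gamma$. By Lemma \ref{monomial} the blowup $U'$ of $U$ is toric. It maps finitely onto the part of $X'$ lying over a neighborhood of $q$. Choose $o'\in U'$ over $q'$. At $o'$ the ideal is generated by a single element $\theta$, either a generator of $\mathfrak n$ or some $\xi_i^{1/c_i}$; we choose the former whenever possible. Put $\xi_j'=\xi_j/\theta^{c_j}$, and let $\mu_1,\mu_2,\dots$ be the exponents of the generators of $\mathfrak n$.

If $\theta=\chi^\mu$, let $M'=M+\ZZ\mu$, let $K'$ be the cone generated by $K$ and the $\mu_k-\mu$, and let $S'=S$. If $\theta=\xi_i^{1/c_i}$, call its exponent $\epsilon$; let $M'=M\oplus\ZZ\epsilon$, let $K'$ be generated by $K$, $\epsilon$, and the $\mu_k-\epsilon$, and let $S'=S\setminus\{i\}$. In either case the open set of $U'$ on which $\theta$ generates has as a finite cover
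$$
\Sigma'\times\CC^{S'},\qquad\Sigma'=\Spec\CC[K'\cap M']\times\CC^r,
$$
where the coordinates on $\CC^{S'}$ are the $\xi_j'$. Replace $o'$ by a point above it. The map of germs from this cover to $(X',q')$ is finite, and it is surjective because $X'$ is normal and the dimensions agree.

The boundary of $\Sigma'$ is the locus where we are over $\partial\Sigma$ or where $\theta=0$. The new local equations are $a_j'=a_j\theta^{c_j}$ and $b_j'=b_j\theta^{c_jm_j}$, and $\theta$ is a function on $\Sigma'$. Thus properties (1) and (2) hold. For $j\notin S$ the function $g_j'=g_j$ is still a unit. For $j\in S$ we have
\begin{equation}\label{newpoly}
g_j'=\frac{g_j}{\theta^{c_jm_j}}=(\text{unit})\cdot\left((\xi_j')^{m_j}+\sum_k\frac{\alpha_{jk}}{\theta^{kc_j}}(\xi_j')^{m_j-k}\right).
\end{equation}
The coefficients are bounded, hence holomorphic. So for $j\in S'$ the order of $g_j'$ at $o'$ in the $\xi_j'$-direction is at most $m_j$.

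In the case $\theta=\xi_i^{1/c_i}$ we must check that $g_i'$ is a unit. Here $\xi_i'=1$, and we claim that the other coefficients in (\ref{newpoly}) vanish at $o'$. Indeed $\bar\alpha_{ik}/\theta^{kc_i}$ vanishes there by Lemma \ref{monomial}, because no generator of $\mathfrak n$ could be chosen as $\theta$. And $(\alpha_{ik}-\bar\alpha_{ik})/\theta^{kc_i}$ is divisible by $\theta$, by (\ref{slow}).

Now translate the coordinates $\xi_j'$ so that they vanish at $o'$, absorbing the change into $\tau_j$. Those for which $g_j'(o')\neq0$ are transferred to the factor $\Sigma'$. Writing that factor as a toric germ, we have a chart at $q'$, and $m_j(q')\leq m_j$ for all $j$.

Finally, one of the generators listed in (\ref{center}) must generate $J$ at $q'$. If it is $e$, then $R'$ is trivial at $q'$. Otherwise $g_{jk}'=g_{jk}/\theta^{c_j(m_j-k)}$ is a unit for some $k<m_j$, and then $m_j(q')<m_j$.
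\end{proof}

\section{Simultaneous resolution}\label{sim}

By a {\em simultaneous embedded resolution} of $V$ we mean a projective modification $\Pi:Y\to W$, with $Y$ smooth, having these properties:
\begin{enumerate}
\item
$\Pi$ is an isomorphism over the complement of the singular locus $Z$.
\item
Near each point of $Y$ there are coordinates $(t_1,\dots,t_l,u_1,\dots,u_n)$, beginning with the given parameters, in which $f\circ\Pi$ is a unit times a monomial in $u$.
\item
The inverse image of $Z$ is a divisor, and the strict transform $\widetilde V$ is smooth.
\end{enumerate}
Each fiber $Y_t$ is then an embedded resolution of $V_t$, and is an isomorphism off the singular locus of $V_t$.

\begin{theorem}\label{main}
Every Zariski equisingular family has a simultaneous embedded resolution over some neighborhood of the origin. If $V$ is singular and the Zariski system is transverse, one can also arrange that the ideal $(x_1,\dots,x_n)$ is generated on $Y$, locally, by a monomial in $u$.
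\end{theorem}

The last assertion implies that the scheme-theoretic inverse image in $\widetilde V$ of $\{x=0\}$ is locally a product over the parameter space. This is Teissier's condition for strong simultaneous resolution.

We will use functorial resolution of singularities in the following form \cite{T1,T2}. Let $X$ be a reduced analytic space, taken near a compact subset, and let $I$ be an ideal with nowhere dense zero set containing the singular locus of $X$. Then there is a projective modification, an isomorphism off that zero set, with smooth source on which $I$ defines a divisor with normal crossings. Its formation commutes with open embeddings and with taking the product with a manifold.

Here is the plan of the proof. We first pass to derived models until the inverse image of $Z$ is entirely exceptional. We cannot go on to resolve $V$ itself in this way, since the Zariski system also singles out smooth points of $V$. Instead we treat the ideal generated by $f$ and a high power of an ideal defining $Z$. A general element of this ideal is then resolved, and by Lemma \ref{approx} it defines a copy of $V$.

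\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $0\in Z$. For a model $X$, let $Z_X$ be the closure of $\pi^{-1}Z\setminus E$. Our first task is to make $Z_X$ empty. If it is not, choose a value $\mm$ taken on $Z_X$ with $|\mm|$ as large as possible; note that $m_n\geq1$. Let $\Gamma$ be the subset of $Z_X$ where this value is taken. It is closed, by semicontinuity.

We claim that $\Gamma$ is open in the set $\Lambda$ on which $\mm(q)=\mm$. Take a chart at $q\in\Gamma$, and a branch of $Z_X$ through $q$. Let $D$ be a component of its inverse image in $U$ which maps onto it. Then $D$ is not in the boundary. By Lemma \ref{sing} there is a set $S_0$, with as many elements as the codimension of $D$, such that $g_j$ vanishes on $D$ for $j\in S_0$. Necessarily $S_0\subset S$. Intersecting $D$ with the hypersurfaces $F_j=0$ for $j\in S\setminus S_0$, we get a germ of dimension at least $\dim\Sigma$. All the $F_j$ vanish on this germ, so it is finite over $\Sigma$, and thus maps onto $\Sigma$. Now at a point of $U$ lying over $\Lambda$ each $F_j$ has a single root. Such a point is the only common zero of the $F_j$ over its image in $\Sigma$, and hence it belongs to $D$. This proves the claim.

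Pass to the derived model along $\Gamma$, with $e=0$. By Theorem \ref{recursion}, at the points of $Z_{X'}$ over $\Gamma$ the value of $|\mm|$ has dropped, and elsewhere nothing has changed. Thus the chosen value no longer occurs, and no new value of the same or larger size has appeared. After finitely many steps $Z_X$ is empty, which means that $E=\pi^{-1}Z$.

Since $\pi$ is a composition of blowups, there is an effective Cartier divisor $H_0$ with support $E$ for which $-H_0$ is relatively ample. Replacing it by a multiple, we may assume that $\OO_X(-H_0)$ is generated by the ideal $\mathfrak b_0=\pi_*\OO_X(-H_0)$, whose zero set is $Z$. By Lemma \ref{sing} and the Nullstellensatz, some power $\mathfrak b=\mathfrak b_0^N$ satisfies
\begin{equation}\label{deep}
\mathfrak b\subset\mathfrak m\cdot((f)+\mathfrak j^2)
\end{equation}
at the origin. Put $H=NH_0$, so that $\mathfrak b\,\OO_X=\OO_X(-H)$.

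Our second task is to separate the set $V_X=\{g_n=0\}$ from the divisor $R$, starting with $R=H$. If they meet, choose a value $\mm$ taken on their intersection with $|\mm|$ as large as possible. Since $m_n\geq1$, the whole set $\Lambda=\{\mm(q)=\mm,\ e(q)=0\}$ lies in this intersection. It is closed and lies over $Z$, so we may take $\Gamma=\Lambda$. By Theorem \ref{recursion}, each point over $\Gamma$ in the derived model either has a smaller value of $|\mm|$ or is off the new $R$. As before, the process ends after finitely many steps.

At each of these steps $R$ decreases by $\Theta$, while $B_n$ increases by $m_n\Theta\geq\Theta$. Thus the inequality $B_n+R\geq H$ is preserved. Let $X$ now denote the final model, and put
$$
I=\bigl((f)+\mathfrak b\bigr)\OO_X .
$$
Near $V_X$ we have $R=0$, so that $f=b_ng_n$ lies in $\OO_X(-H)$ and $I=\OO_X(-H)$. Away from $V_X$, the function $f$ vanishes only on $E$. In both cases $I$ is generated by functions vanishing only on $E$, and its zero set is exactly $E$. Applying Lemma \ref{trivial} to the charts, we see that the pair $(X,I)$ is everywhere locally a product over the parameter space.

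Let $Y\to X$ be the functorial resolution of this pair, and let $\pi_Y:Y\to W$ be the composite. By functoriality, $Y$ is smooth over the parameter space, the ideal $I\OO_Y$ is invertible, and its zero set $E_Y=\pi_Y^{-1}Z$ has normal crossings relative to the parameters. Moreover $\pi_Y$ is an isomorphism over $W\setminus Z$.

Let $\beta_1,\dots,\beta_p$ generate $\mathfrak b$. Together with $f$, they are sections of the line bundle $I\OO_Y$ having no common zero. By the Bertini--Sard theorem, for general constants $\lambda_i$ the section
$$
\tilde f=f+\sum\lambda_i\beta_i
$$
vanishes transversely on each stratum into which $E_Y$ divides the fiber $Y_0$. Its zero set is therefore smooth, and forms with $E_Y$ a divisor having relative normal crossings at all points of $Y_0$. Since $\pi_Y$ is proper, this remains true over a neighborhood of the origin. Thus $\pi_Y$ satisfies conditions (2) and (3) for the function $\tilde f$.

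By (\ref{deep}) and Lemma \ref{approx}, there is an automorphism $\Phi$ of $(W,0)$ which preserves $t$, is the identity on $Z$, and makes $f\circ\Phi$ a unit times $\tilde f$. Then $\Pi=\Phi\circ\pi_Y$ is a simultaneous embedded resolution of $V$.

Suppose finally that the system is transverse. Then $d_n\geq2$, and $Z$ contains $\{x=0\}$. Let $X$ be the ordinary blowup of $\{x=0\}$, with exceptional divisor $\Theta$, and put $A_j=\Theta$ and $B_j=d_j\Theta$. This is a model. Indeed, at a point of $\Theta$ let $x_i$ be the first coordinate which generates the ideal $(x)$. Use $x_i$ as the toric coordinate, and put $\xi_j=x_j/x_i$ for $j\neq i$. By transversality $f_j/x_i^{d_j}$ is a monic polynomial in $\xi_j$ when $j\neq i$. When $j=i$ it is a unit, because $\xi_1,\dots,\xi_{i-1}$ vanish at the point. We obtain a chart just as in the proof of Theorem \ref{recursion}. If we start the construction from this model, then $(x)\OO_Y$ is invertible, with zero set in $E_Y$. Since $\Phi$ fixes $\{x=0\}$ pointwise, it preserves the ideal $(x)$.
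\end{proof}

As a small example of the recursion, take $f_1=x_1$ and $f_2=x_2^2-x_1^3$. The weights are $(3,1)$, and $\mm=(1,2)$ at the origin. The first center is $J\sim(x_1^{1/3},x_2)$. In the chart $x_1=\theta^3$, $x_2=\theta\xi_2$ we find
$$
g_2=\xi_2^2-\theta^7,\qquad\mm=(0,2),
$$
and the first task is done. With $e=\theta^N$ for large $N$, the next center is $J\sim(\theta^{7/2},\xi_2)$. The substitution $\theta=s^2$, $\xi_2=s^7\xi_2'$ gives
$$
g_2=(\xi_2')^2-1,\qquad\mm=(0,1),\qquad e=s^{2N-7}.
$$
One more blowup, of $(s^{2N-7},\xi_2'-1)$, separates the curve from $R$.

\section{Smooth centers}\label{smooth}

The weights in our construction cannot be traded for blowups of the classical kind. Call a sequence of blowups {\em permissible} if its centers are smooth and, as long as the strict transform of $V$ is singular, lie in its singular locus. The algorithms whose behavior in families is studied in \cite{ENV} choose their centers in this way.

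\begin{theorem}\label{counter}
The family of surfaces defined by
$$
f=y^{12}+z^{12}+x^3z^9+x^{11}y^4z+x^{21}+t\,x^8y^7
$$
is Zariski equisingular for general linear projections. No permissible sequence of blowups is a simultaneous embedded resolution of it.
\end{theorem}

The singularities are isolated, so by Brian\c{c}on and Henry \cite{BH} the family is equisingular in Zariski's generic sense. It is designed so that two blowups produce a singularity of the kind found by Brian\c{c}on and Speder \cite{BS}.

\begin{proof}
The projectivized tangent cone is the curve $C_1$ defined by $y^{12}+z^{12}+x^3z^9=0$. Its only singular point is $(1:0:0)$. Blowing up the $t$-axis by $y=xy_1$, $z=xz_1$, we obtain
$$
y_1^{12}+z_1^{12}+z_1^9+x^4y_1^4z_1+x^9+t\,x^3y_1^7 .
$$
The new tangent cone $C_2$ is defined by $z_1^9+x^4y_1^4z_1+x^9=0$, and its only singular point is $(0:1:0)$. Blowing up again, by $x=AB$, $y_1=B$, $z_1=BX$, we obtain
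\begin{equation}\label{bs}
\bigl(B^3+tA^3B+X^9+A^4X\bigr)+B^3X^{12}+A^9 .
\end{equation}
Give $X,A,B$ the weights $1,2,3$. The part in parentheses is weighted homogeneous with an isolated singularity, and the other terms have higher weight. Hence at each of these three stages the singular locus is a single section over the $t$-axis.

A permissible center is either this section or a point of it. Blowing up a point would create an exceptional divisor inside a fiber, which condition (2) forbids. So a permissible simultaneous resolution must begin by blowing up the three sections. After the third blowup, in the chart $A=u$, $B=uB_1$, $X=uX_1$, the strict transform is
$$
B_1^3+t\,uB_1+X_1u^2+(\text{a multiple of }u^6).
$$
Slice it by $X_1=c$ for a general constant $c$. By Sard's theorem, a simultaneous resolution would induce a smooth family of curves normalizing these slices, on which the set $u=0$ is an unramified covering of the $t$-axis. The number of branches at $u=B_1=0$ would then be independent of $t$. But the slice has a node for $t\neq0$ and a cusp for $t=0$. This proves the second assertion.

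For the first, project by $(x+az,\,y+bz)$ with $a$ and $b$ general. Since $C_1$ is reduced of degree 12, the discriminant has multiplicity $12\cdot11=132$. It is the image of the polar curve $f=f_z-af_x-bf_y=0$. We find branches of this curve by taking initial forms for three systems of weights on $(x,y,z)$. Each simple solution of the initial equations lifts to a branch, by the implicit function theorem.

For the weights $(1,1,1)$, we are looking for the tangents to $C_1$ through a general point. The singular point has the type of $z^9+y^{12}$ and absorbs $88+8=96$ intersections with the polar, leaving 36 simple tangents. They give 36 smooth branches of the discriminant, transverse to each other and to the first coordinate axis.

For the weights $(1,2,2)$, set $x=1$. The initial equations define the critical points of $y+bz$ on the smooth affine curve $z^9+y^4z+1=0$. At its only point at infinity, the curve and its polar are $X^9+A^4X+A^9$ and $9X^8+A^4-4bA^4X$, which have intersection number 36. So there are $72-36=36$ critical points. For general $b$ they are simple and have distinct critical values $\kappa$. They give 36 smooth branches of the discriminant, of the form $(s,\kappa s^2+\cdots)$.

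For the weights $(5,8,9)$, again with $x=1$, the initial equations are
$$
y^{12}+z^9+y^4z+ty^7=0,\qquad9z^8+y^4=0 .
$$
For $t=0$ and $yz\neq0$ they are equivalent to $y^4=-9z^8$ and $z^{15}=-8/729$. There are 60 simple solutions, and their $y$-coordinates are distinct, since $y$ determines both $z^8$ and $z^9$. The same is then true for small $t$. The solutions fall into 12 orbits under the fifth roots of unity. They give 12 branches of the discriminant, of the form $(s^5,y_0s^8+\cdots)$, with distinct values of $y_0^5$.

The multiplicities of these branches add up to $36+36+60=132$. So there are no others, and the discriminant is reduced. The characteristic exponents and mutual contacts of its branches do not depend on $t$. By Zariski's theorem for plane curves \cite{Z1}, a further transverse projection completes a Zariski system.
\end{proof}

The family in parentheses in (\ref{bs}) is itself Zariski equisingular, for the non-transverse projection along $X$. Indeed its discriminant is a combination of $A^{36}$ and $(B^3+tA^3B)^8$ with nonzero coefficients, which is reduced and weighted homogeneous. By the same slicing argument, it has no simultaneous embedded resolution by blowups of any smooth centers lying over $Z$, permissible or not. We do not know whether smooth centers lying over $Z$ always suffice for a transverse system.

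\begin{thebibliography}{99}

\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin, and J. W{\l}odarczyk, {\em Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.

\bibitem{ATW} D. Abramovich, M. Temkin, and J. W{\l}odarczyk, {\em Principalization of ideals on toroidal orbifolds}, J. Eur. Math. Soc. 22 (2020), 3805--3866.

\bibitem{AC} N. A'Campo, {\em Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973), 113--118.

\bibitem{BM} C. Ban and L. J. McEwan, {\em Canonical resolution of a quasi-ordinary surface singularity}, Canad. J. Math. 52 (2000), 1149--1163.

\bibitem{BH} J. Brian\c{c}on and J.-P. Henry, {\em \'Equisingularit\'e g\'en\'erique des familles de surfaces \`a singularit\'e isol\'ee}, Bull. Soc. Math. France 108 (1980), 259--281.

\bibitem{BS} J. Brian\c{c}on and J.-P. Speder, {\em La trivialit\'e topologique n'implique pas les conditions de Whitney}, C. R. Acad. Sci. Paris S\'er. A 280 (1975), 365--367.

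\bibitem{ENV} S. Encinas, A. Nobile, and O. Villamayor, {\em On algorithmic equi-resolution and stratification of Hilbert schemes}, Proc. London Math. Soc. 86 (2003), 607--648.

\bibitem{GP} P. D. Gonz\'alez P\'erez, {\em Toric embedded resolutions of quasi-ordinary hypersurface singularities}, Ann. Inst. Fourier 53 (2003), 1819--1881.

\bibitem{KM} G. Kennedy and L. J. McEwan, {\em Monodromy of plane curves and quasi-ordinary surfaces}, arXiv:0902.2580.

\bibitem{La} H. Laufer, {\em Strong simultaneous resolution for surface singularities}, in Complex Analytic Singularities, Adv. Stud. Pure Math. 8 (1987), 207--214.

\bibitem{Le} L\^e D\~ung Tr\'ang, {\em Calcul du nombre de cycles \'evanouissants d'une hypersurface complexe}, Ann. Inst. Fourier 23 (1973), 261--270.

\bibitem{LT} M. Lejeune-Jalabert and B. Teissier, {\em Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}, Ann. Fac. Sci. Toulouse Math. 17 (2008), 781--859.

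\bibitem{Li} J. Lipman, {\em Equisingularity and simultaneous resolution of singularities}, in Resolution of Singularities (Obergurgl, 1997), Progr. Math. 181 (2000), 485--505.

\bibitem{Lu} I. Luengo, {\em A counterexample to a conjecture of Zariski}, Math. Ann. 267 (1984), 487--494.

\bibitem{Pa} A. Parusi\'nski, {\em Algebro-geometric equisingularity of Zariski}, in Handbook of Geometry and Topology of Singularities II, Springer, 2021; arXiv:2010.08927.

\bibitem{PP} A. Parusi\'nski and L. P\u{a}unescu, {\em Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity}, Adv. Math. 309 (2017), 254--305.

\bibitem{Q} M. H. Quek, {\em Logarithmic resolution via weighted toroidal blow-ups}, Algebr. Geom. 9 (2022); arXiv:2005.05939.

\bibitem{Te} B. Teissier, {\em R\'esolution simultan\'ee I, II}, in S\'eminaire sur les Singularit\'es des Surfaces, Lecture Notes in Math. 777, Springer, 1980.

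\bibitem{T1} M. Temkin, {\em Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012), 2207--2254.

\bibitem{T2} M. Temkin, {\em Functorial desingularization over $\QQ$: boundaries and the embedded case}, Israel J. Math. 224 (2018), 455--504.

\bibitem{To} J.-C. Tougeron, {\em Id\'eaux de fonctions diff\'erentiables I}, Ann. Inst. Fourier 18 (1968), 177--240.

\bibitem{Va} A. N. Varchenko, {\em The relation between topological and algebro-geometric equisingularities according to Zariski}, Funct. Anal. Appl. 7 (1973), 87--90.

\bibitem{Vi} O. Villamayor, {\em On equiresolution and a question of Zariski}, Acta Math. 185 (2000), 123--159.

\bibitem{Z1} O. Zariski, {\em Studies in equisingularity I}, Amer. J. Math. 87 (1965), 507--536.

\bibitem{Z2} O. Zariski, {\em Some open questions in the theory of singularities}, Bull. Amer. Math. Soc. 77 (1971), 481--491.

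\bibitem{Z3} O. Zariski, {\em Foundations of a general theory of equisingularity on $r$-dimensional algebroid and algebraic varieties, of embedding dimension $r+1$}, Amer. J. Math. 101 (1979), 453--514.

\end{thebibliography}

\end{document}
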